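\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{cite}

\newcommand{\Or}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cx}{\leq_{\rm cx}}
\DeclareMathOperator{\Var}{Var}

\numberwithin{equation}{section}
\newtheorem{result}{Result}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

\title{Monotonicity and KPZ universality for\\ exclusion processes with inhomogeneous rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nearest neighbor exclusion process on $\Z$ with constant drift and with a symmetric jump rate which is an arbitrary bounded function of space and time. No exact formula is known for this model. For step initial condition we prove that the height profile increases stochastically with the symmetric rate. We deduce that at any given time it can be coupled with the profile of the totally asymmetric process, with mean error bounded by an explicit constant. This gives the Airy$_2$ process in the limit, and the GUE Tracy-Widom law with the optimal error $t^{-1/3}$. We also prove convergence to the KPZ fixed point for all continuous initial profiles of at most linear growth. In the stationary case the monotonicity holds in the convex order. As a consequence, the rescaled height of the stationary KPZ equation decreases in convex order towards its Baik-Rains limit.
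\end{abstract}

\section{Introduction and results}\label{SectIntro}
An exclusion process on $\Z$ defines a growing interface $h_t(x)$, whose slope records the positions of the particles. If the particles have a drift, the interface is expected to belong to the Kardar-Parisi-Zhang (KPZ) class~\cite{KPZ86}: its fluctuations have size $t^{1/3}$, are correlated over distances $t^{2/3}$, and have limit laws which depend only on the initial condition. The drift produces the nonlinearity of the growth, while the symmetric part of the jump rates acts as viscosity and noise. Universality predicts that the symmetric part has no influence on the limit, even if it is disordered. In this paper we prove this for nearest neighbor jumps.

\medskip
\emph{Solvable models.} For the totally asymmetric simple exclusion process (TASEP), the step initial condition leads to the GUE Tracy-Widom distribution $F_{\rm GUE}$ and to the Airy$_2$ process~\cite{Jo00,Jo03,BF08}, the stationary one to the Baik-Rains distribution~\cite{BR00,FS06,BFP10}, and general ones to the KPZ fixed point~\cite{MQR21}. The same limits hold if jumps to the left are allowed at a constant rate (ASEP), see~\cite{TW09,Agg18,QS23,ACH24}. Ferrari and Frings~\cite{FF11} computed the first correction to the one-point law for step initial condition. They found that ASEP and TASEP differ at that order by a constant shift of the height.

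\medskip
\emph{Other models.} Much less is known without exact formulas. Quastel and Sarkar~\cite{QS23} compare finite range exclusion processes with TASEP by Dirichlet form estimates, see also~\cite{DZ24}. These works concern translation invariant rates and do not reach the microscopic scale. For inhomogeneous rates there are some specially designed solvable systems~\cite{KPS19}. In general inhomogeneities can matter: an arbitrarily small decrease of the rate on one bond of TASEP changes the maximal current~\cite{BSS14}.

\medskip
We consider the following two models.

\emph{(a) Exclusion process with constant drift.} Each site of $\Z$ is occupied ($\eta_x=1$) or empty ($\eta_x=0$). A \emph{rate field} is a family $c=(c_x(t))_{x\in\Z}$ of measurable functions of $t\geq0$ with $0\leq c_x(t)\leq\bar c<\infty$. At time $t$, provided that the target site is empty, a particle jumps
\begin{equation}
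\textrm{from $x-1$ to $x$ at rate }1+c_x(t),\qquad \textrm{from $x$ to $x-1$ at rate }c_x(t).
\end{equation}
A \emph{height function} is a map $h:\Z\to\Z$ with $h(0)$ even and $h(x+1)-h(x)=1-2\eta_x$. A jump from $x-1$ to $x$ raises $h(x)$ by $2$, and the reverse jump lowers it by $2$. We write $h^c_t$ for the height function at time $t$. Thus $h^0$ is TASEP and $h^{\bar c}$ is ASEP. The \emph{step initial condition} is $h_0(x)=|x|$. In the \emph{stationary initial condition}, $h_0(0)=0$ and the $\eta_x$ are independent Bernoulli variables of mean $\rho\in(0,1)$. This law of $\eta$ is invariant for every $c$, since it is invariant for TASEP and under the exchange of two sites.

\emph{(b) Stationary KPZ equation.} This is the Cole-Hopf solution of
\begin{equation}
\partial_T{\cal H}=\tfrac12\partial_X^2{\cal H}+\tfrac12(\partial_X{\cal H})^2+\xi,
\end{equation}
where $\xi$ is space-time white noise and ${\cal H}(0,\cdot)$ is an independent two-sided standard Brownian motion.

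\medskip
\emph{Results.} Increasing $c$ adds jumps in both directions, so the usual coupling by common clocks does not order the height functions. Nevertheless their laws are ordered.
\begin{result}\label{ResMon}
Consider the step initial condition and two rate fields $c\leq c'$. For every $t$ there is a coupling in which $h^c_t(x)\leq h_t^{c'}(x)$ for all $x\in\Z$.
\end{result}
Hence the inhomogeneous model lies between TASEP and ASEP. The distance between these two is controlled by the constant
\begin{equation}\label{eqa}
a(\bar c)=\sum_{n\geq1}\frac{q^n}{1-q^n},\qquad q=\frac{\bar c}{1+\bar c},
\end{equation}
which appears in~\cite{FF11} as an asymptotic shift. We show that it gives an upper bound at all times.
\begin{result}\label{ResStep}
Consider the step initial condition and a rate field $c\leq\bar c$. For every $t$ there is a coupling in which, for all $x\in\Z$,
\begin{equation}\label{eqCoupling}
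h^0_t(x)\leq h^c_t(x)\quad\textrm{and}\quad \E\bigl(h^c_t(x)-h^0_t(x)\bigr)\leq 2a(\bar c).
\end{equation}
\end{result}
In Corollary~\ref{CorAiry} we deduce convergence to the Airy$_2$ process, and to $F_{\rm GUE}$ with error $\Or(t^{-1/3})$. Corollary~\ref{CorIID} treats unbounded random rates. To our knowledge, Results~\ref{ResMon} and~\ref{ResStep} are new already for constant $c$.

For other initial conditions we use the scaling
\begin{equation}\label{eqScaling}
\fh^\e(T,X)=\e^{1/2}\bigl(\e^{-3/2}T-h_{2\e^{-3/2}T}(2\e^{-1}X)\bigr),
\end{equation}
with linear interpolation in space. The rate field may depend on $\e$, but its bound $\bar c$ is fixed. The next result is proven in Section~\ref{SectGeneral}.
\begin{result}\label{ResFP}
Assume that the deterministic initial profiles $\fg^\e=\fh^\e(0,\cdot)$ converge locally uniformly to $\fg$, and that $|\fg^\e(X)|\leq K(1+|X|)$ for some constant $K$. Then $\fh^\e$ converges in law to the KPZ fixed point started from $\fg$, jointly at finitely many times and locally uniformly in space.
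\end{result}
In particular, the alternating initial condition leads to the Airy$_1$ process and the GOE Tracy-Widom distribution.

In the stationary case the mean height does not depend on $c$, and the stochastic order is replaced by the convex order. We write $A\cx B$ if $\E\varphi(A)\leq\E\varphi(B)$ for all convex $\varphi$. Let $\zeta_{\rm BR}$ have the Baik-Rains distribution with parameter zero.
\begin{result}\label{ResStat}
For the stationary initial condition, $c\leq c'$ implies $h^c_t(x)\cx h^{c'}_t(x)$ for all $x$ and $t$. For the stationary KPZ equation, the random variables
\begin{equation}
A_T(X)=T^{-1/3}\bigl({\cal H}(T,T^{2/3}X)+T/24\bigr)
\end{equation}
satisfy $A_{T'}(X)\cx A_T(X)$ for $0<T\leq T'$, and $2^{-1/3}\zeta_{\rm BR}\cx A_T(0)$.
\end{result}
It is known that $A_T(0)$ converges in law to $2^{-1/3}\zeta_{\rm BR}$ as $T\to\infty$~\cite{BCFV15}. By Result~\ref{ResStat} the whole crossover is monotone. For example, $T^{-2/3}\Var{\cal H}(T,0)$ is non-increasing and never smaller than $2^{-2/3}\Var\zeta_{\rm BR}$. The proof is in Section~\ref{SectStat}, where we also obtain the Baik-Rains limit for the inhomogeneous model.

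\begin{remark}
No regularity, periodicity or ergodicity of $c$ is assumed, so the results hold for every realization of a bounded random environment. The assumption of constant drift cannot simply be dropped, by the slow bond example above. The couplings in Results~\ref{ResMon} and~\ref{ResStep} are for one fixed time; we do not claim an ordering of whole trajectories.
\end{remark}

\section{Strategy and the comparison inequality}\label{SectStrategy}
We use a measure $\Pi$ on height functions with two properties. The symmetric jumps are reversible for $\Pi$, and the adjoint of the full generator is, up to a constant, the generator with the opposite drift. The second property implies that a decreasing density with respect to $\Pi$ stays decreasing. By the first, additional symmetric jumps then move mass upwards.

For finite Markov chains with a common invariant law, this mechanism is that of the censoring inequality of Peres and Winkler~\cite{PW13} and of the comparison inequalities of Fill and Kahn~\cite{FK13}. Here $\Pi$ has infinite mass and is only an eigenmeasure. Its eigenvalue equation is a form of the exponential identity for two-sided initial conditions which goes back to Rains~\cite{Ra00}, see~\cite{LS23} for ASEP.

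\subsection{On the graphical construction}\label{SectGraph}
Attach to each $x$ two independent Poisson clocks, of rates $1+c_x(t)$ and $c_x(t)$. When they ring, replace $h(x)$ respectively by
\begin{equation}\label{eqUpdate}
\min\{h(x-1),h(x+1)\}+1\qquad\textrm{and}\qquad\max\{h(x-1),h(x+1)\}-1.
\end{equation}
Using the same clocks for all initial conditions we have the following standard properties.
\begin{itemize}
\item[(G1)] The evolution preserves the pointwise order of height functions and commutes with the addition of even constants.
\item[(G2)] It also preserves the pointwise order of the occupation variables.
\item[(G3)] If no clock at $y$ or at $y'$ rings before time $t$, then $h_t$ on $[y,y']$ depends only on the clocks and the initial heights in $[y,y']$.
\end{itemize}
Each position has no ring before time $t$ with probability at least $e^{-(1+2\bar c)t}$, independently of the others. So (G3) defines the process on $\Z$ and lets us approximate it by finite systems.

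\subsection{On the comparison in a finite box}
Fix $N\geq1$ and $\rho_-,\rho_+\in(0,1)$. A height function on $\{-N,\ldots,N\}$ determines $\eta_{-N},\ldots,\eta_{N-1}$. We complete this list by the numbers $\eta_{-N-1}:=\rho_-$ and $\eta_N:=\rho_+$, and for $|x|\leq N$ we set
\begin{equation}
u_x=\eta_{x-1}(1-\eta_x),\qquad d_x=(1-\eta_{x-1})\eta_x.
\end{equation}
Let $h^{x\pm}$ be obtained from $h$ by adding $\pm2$ to $h(x)$. Define
\begin{equation}
U_xF(h)=u_x\bigl(F(h^{x+})-F(h)\bigr),\qquad D_xF(h)=d_x\bigl(F(h^{x-})-F(h)\bigr),
\end{equation}
and $S_x=U_x+D_x$. The generators with drift to the right and to the left are
\begin{equation}
L^c_s=\sum_{|x|\leq N}\bigl(U_x+c_x(s)S_x\bigr),\qquad \widehat L^c_s=\sum_{|x|\leq N}\bigl(D_x+c_x(s)S_x\bigr).
\end{equation}
Both chains have property (G1). Indeed, at $x=\pm N$ they perform the updates (\ref{eqUpdate}) with the only available neighbor, at rates which do not depend on $h$. Let $P^c_{s,t}$ be the transition operator of $L^c$ from time $s$ to time $t$.

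Write $\rho_x=\rho_-$ for $x<0$ and $\rho_x=\rho_+$ for $x\geq0$. Set
\begin{equation}\label{eqPi}
\Pi(h)=\omega^{h(0)/2}\prod_{x=-N}^{N-1}\rho_x^{\eta_x}(1-\rho_x)^{1-\eta_x},\qquad \omega=\frac{\rho_-(1-\rho_+)}{\rho_+(1-\rho_-)},
\end{equation}
and $\langle G,F\rangle=\sum_h\Pi(h)G(h)F(h)$. We call a pair $(G,F)$ of bounded functions \emph{admissible} if for some $\theta\in\R$
\begin{equation}\label{eqNorms}
\sum_h\Pi(h)|G(h)|e^{\theta h(0)}<\infty\quad\textrm{and}\quad\sup_h|F(h)|e^{-\theta h(0)}<\infty.
\end{equation}
One jump changes $\Pi(h)$ and $e^{\theta h(0)}$ by bounded factors. Hence $U_x$ and $D_x$ are bounded operators for both norms in (\ref{eqNorms}), and all the sums below converge absolutely.

\begin{lem}\label{LemAdjoint}
Let $\kappa=\rho_+-\rho_-$. For an admissible pair,
\begin{align}
\langle G,S_xF\rangle&=-\sum_h\Pi(h)u_x(h)\bigl(G(h^{x+})-G(h)\bigr)\bigl(F(h^{x+})-F(h)\bigr),\label{eqDirichlet}\\
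\langle G,L^c_sF\rangle&=\langle(\widehat L^c_s+\kappa)G,F\rangle.\label{eqAdjoint}
\end{align}
\end{lem}
\begin{proof}
Whenever $u_x(h)\neq0$ we have
\begin{equation}\label{eqBalance}
\Pi(h)u_x(h)=\Pi(h^{x+})d_x(h^{x+}).
\end{equation}
For $0<|x|<N$ this holds because the jump exchanges two sites of equal density. For $x=0$ the product in (\ref{eqPi}) is multiplied by $\omega^{-1}$ and the prefactor by $\omega$. For $x=\pm N$ the weight of the boundary site times the rate equals $\rho_\pm(1-\rho_\pm)$ on both sides.

From (\ref{eqBalance}) we get (\ref{eqDirichlet}), which is symmetric in $G$ and $F$, and also
\begin{equation}
\langle G,U_xF\rangle=\langle D_xG,F\rangle+\langle G,(d_x-u_x)F\rangle.
\end{equation}
Since $d_x-u_x=\eta_x-\eta_{x-1}$, these differences sum to $\rho_+-\rho_-$. This gives (\ref{eqAdjoint}).
\end{proof}

\begin{prop}\label{PropBox}
Let $c\leq c'$, and let $(G,F)$ be admissible with $F$ increasing. If $G$ is decreasing, then
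\begin{equation}\label{eqCompare}
\langle G,P^c_{0,t}F\rangle\leq\langle G,P^{c'}_{0,t}F\rangle.
\end{equation}
If $G$ is increasing, the opposite inequality holds.
\end{prop}
\begin{proof}
Let $G$ be decreasing, and let $G_s$ solve $\partial_sG_s=\widehat L^c_sG_s$ with $G_0=G$. Then $G_s(h)$ is the mean of $G$ at time $s$ for the chain which starts from $h$ and has generator $\widehat L^c_{s-r}$ at time $r$. By (G1), $G_s$ is decreasing. Likewise $F_s=P^{c'}_{s,t}F$ is increasing, and $\partial_sF_s=-L_s^{c'}F_s$. The function $\phi(s)=e^{\kappa s}\langle G_s,F_s\rangle$ is absolutely continuous. By (\ref{eqAdjoint}), for almost every $s$,
\begin{equation}
\phi'(s)=e^{\kappa s}\langle G_s,(L^c_s-L^{c'}_s)F_s\rangle=-e^{\kappa s}\sum_x\bigl(c'_x(s)-c_x(s)\bigr)\langle G_s,S_xF_s\rangle.
\end{equation}
By (\ref{eqDirichlet}) this is non-positive. Hence
\begin{equation}
e^{\kappa t}\langle G_t,F\rangle=\phi(t)\leq\phi(0)=\langle G,P^{c'}_{0,t}F\rangle.
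\end{equation}
The left side does not depend on $c'$, and for $c'=c$ there is equality. This proves (\ref{eqCompare}). For increasing $G$, apply it to $-G$.
\end{proof}

\subsection{On the comparison on $\Z$ (Result~\ref{ResMon})}
Let $\rho_-\neq\rho_+$ and $k\in2\Z$. We denote by $\nu$ the following law on height functions on $\Z$. The $\eta_x$ are independent Bernoulli variables of mean $\rho_x$. Independently of them, $h(0)$ has weights proportional to $\omega^{h(0)/2}$, restricted to $h(0)\leq k$ if $\rho_->\rho_+$ and to $h(0)\geq k$ if $\rho_-<\rho_+$. A function is \emph{local} if it depends on finitely many heights.

\begin{cor}\label{CorZ}
Let $h_0$ have law $\nu$, let $c\leq c'$, and let $F,G$ be bounded local functions with $F$ increasing and $G\geq0$. If $\rho_->\rho_+$ and $G$ is decreasing, then
\begin{equation}
\E\bigl(G(h_0)F(h^c_t)\bigr)\leq\E\bigl(G(h_0)F(h^{c'}_t)\bigr).
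\end{equation}
If $\rho_-<\rho_+$ and $G$ is increasing, the opposite inequality holds.
\end{cor}
\begin{proof}
In the first case the marginal of $\nu$ in the box is proportional to $\Id_{h(0)\leq k}\,\Pi(h)$. The function $G\,\Id_{h(0)\leq k}$ is decreasing, and together with $F$ it is admissible with $\theta=0$. Apply Proposition~\ref{PropBox} and let $N\to\infty$, using (G3). In the second case use the increasing function $G\,\Id_{h(0)\geq k}$.
\end{proof}

\begin{proof}[Proof of Result~\ref{ResMon}]
Take $G=1$ and $k=0$, and let $\rho_-\to1$, $\rho_+\to0$. Then $\omega\to\infty$, so on any finite interval $h_0(x)=|x|$ with probability tending to one. By (G3) we obtain $\E F(h^c_t)\leq\E F(h^{c'}_t)$ for the step initial condition and all bounded increasing local $F$. Strassen's theorem gives an ordered coupling on each finite interval. A weak limit point of these couplings is an ordered coupling on $\Z$.
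\end{proof}

\section{Step initial condition}\label{SectStep}
\subsection{The distance to TASEP (Result~\ref{ResStep})}
Fix $x$ and $t$. Let $J^c$ be the number of particles in $[x,\infty)$ at time $t$, so that $h^c_t(x)=x+2J^c$. Let $\bar c>0$ and $q=\bar c/(1+\bar c)$, and set
\begin{equation}\label{eqPsi}
\psi_0(z)=\frac1{1+q^z},\qquad\psi(z)=\prod_{i\geq0}\psi_0(z+i),\qquad w(z)=\psi_0(z)-\psi(z).
\end{equation}
We use one exact formula, due to Borodin and Olshanski~\cite{BO17}. There is a random subset $Z$ of $\{0,1,\ldots\}$ (a shifted discrete Laguerre ensemble), whose law depends on $x$ and $t$ but not on $q$, such that
\begin{equation}\label{eqBO}
\E\,\psi(J^{\bar c}-u)=\E\prod_{z\in Z}\psi_0(z-u),\qquad u\in\R.
\end{equation}
In~\cite{BO17} the jump rates are $1$ and $q$, and the parameter of the ensemble is $1-q$ times the elapsed time. In our units this product is $t$.

\begin{prop}\label{PropShift}
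Let $\Delta(k)=\Pb(J^{\bar c}\geq k)-\Pb(J^0\geq k)$. Then
\begin{equation}\label{eqDelta}
\sum_{k\in\Z}\Delta(k)\leq a(\bar c)\qquad\textrm{and}\qquad0\leq\Delta(k)\leq C\,\E\bigl(q^{|J^0-k|}\bigr),
\end{equation}
where $C$ depends only on $\bar c$.
\end{prop}
\begin{proof}
The product in (\ref{eqBO}) lies between $\psi(\min Z-u)$ and $\psi_0(\min Z-u)$.\footnote{Reducing such a product to its extreme point is a known device for tail bounds, see e.g.~\cite{DH24}.} Take $u=k-\frac12$ with $k\in\Z$ and let $\bar c\to0$. Both $\psi(j-u)$ and $\psi_0(j-u)$ tend to $\Id_{j\geq k}$, uniformly in $j\in\Z$. Moreover $J^{\bar c}\to J^0$ in law by (G3). Hence $\min Z$ has the law of $J^0$.

Going back to a fixed $\bar c$, we conclude that $\E\psi(J^{\bar c}-u)\leq\E\psi_0(J^0-u)$. Subtract $\E\psi(J^0-u)$ on both sides. With $b(j)=\psi(j)-\psi(j-1)$ we obtain
\begin{equation}\label{eqConv}
\sum_{k\in\Z}\Delta(k)\,b(k-u)\leq\E\,w(J^0-u),\qquad u\in\Z.
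\end{equation}
The numbers $b(j)$ are positive and sum to one, and $\Delta\geq0$ by Result~\ref{ResMon}. By Lemma~\ref{LemSum}, summing (\ref{eqConv}) over $u$ gives the first bound. Keeping only the term $k=u$ gives the second one, with $C=1/((1-q)b(0))$.
\end{proof}

\begin{proof}[Proof of Result~\ref{ResStep}]
Take the coupling of $h^0_t$ and $h^c_t$ from Result~\ref{ResMon}. The same result for the pair $c\leq\bar c$ gives
\begin{equation}
\E\bigl(h^c_t(x)-h^0_t(x)\bigr)\leq2\bigl(\E J^{\bar c}-\E J^0\bigr)=2\sum_k\Delta(k)\leq2a(\bar c).\qedhere
\end{equation}
\end{proof}

\begin{remark}
The expansion in~\cite[Corollary~4.3]{FF11} implies that the constant in (\ref{eqCoupling}) is the best possible. For $x=0$ and $t\to\infty$ it shows that the terms $\Delta(k)$ with rescaled height in $[-R,R]$ add up to $a(\bar c)(F_{\rm GUE}(R)-F_{\rm GUE}(-R))+o(1)$, and the other terms are non-negative. We do not use this below.
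\end{remark}

\subsection{Limit laws}
Fix $v\in(-1,1)$. For $u\in\R$ let $x=\lfloor vt+2^{1/3}(1-v^2)^{1/3}ut^{2/3}\rfloor$ and
\begin{equation}
h^{\rm resc}_t(u)=\frac{\frac12(t+x^2/t)-h^c_t(x)}{2^{-1/3}(1-v^2)^{2/3}t^{1/3}}.
\end{equation}

\begin{cor}\label{CorAiry}
As $t\to\infty$, the finite-dimensional distributions of $h_t^{\rm resc}$ converge to those of the Airy$_2$ process. This remains true if $c$ and $\bar c$ depend on the final time $t$, provided that $\bar c\ln(2+\bar c)=o(t^{1/3})$. For fixed $\bar c$,
\begin{equation}\label{eqRate}
\Pb\bigl(h_t^{\rm resc}(0)\leq s\bigr)=F_{\rm GUE}(s)+\Or(t^{-1/3}),
\end{equation}
uniformly in $c\leq\bar c$ and in $s$ in a bounded set.
\end{cor}
\begin{proof}
The convergence to the Airy$_2$ process holds for TASEP~\cite{Jo03,BF08}. By (\ref{eqCoupling}) it carries over whenever $a(\bar c)=o(t^{1/3})$, and Lemma~\ref{LemSum} gives the stated condition.

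We next check (\ref{eqRate}) for TASEP. By~\cite{Jo00}, $\Pb(J^0\geq n)$ is the probability that the largest eigenvalue of a standard complex Wishart matrix with parameters $n$ and $m=n+x$ is at most $t$. By El Karoui's theorem~\cite{EK06}, this equals $F_{\rm GUE}((t-\mu)/\varsigma)+\Or(t^{-2/3})$ as long as the argument is bounded, where
\begin{equation}
\mu=(\sqrt m+\sqrt n)^2+\Or(1),\qquad\varsigma=\frac{(\sqrt m+\sqrt n)^{4/3}}{(mn)^{1/6}}\bigl(1+\Or(t^{-1})\bigr).
\end{equation}
For the value of $n$ which corresponds to $s$, a Taylor expansion gives $(t-\mu)/\varsigma=s+\Or(t^{-1/3})$. So (\ref{eqRate}) holds for $c=0$.

In particular $\Pb(J^0=j)=\Or(t^{-1/3})$ for all $j$ in a bounded window of the rescaled variable. The second bound in (\ref{eqDelta}), used with a slightly larger window, then gives $\Delta(n)=\Or(t^{-1/3})$. Finally, $0\leq\Pb(J^c\geq n)-\Pb(J^0\geq n)\leq\Delta(n)$ by Result~\ref{ResMon}.
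\end{proof}
The order of the error in (\ref{eqRate}) is optimal, because the left side is constant on intervals of length of order $t^{-1/3}$.

\begin{cor}\label{CorIID}
Let $c_x\geq0$ be i.i.d.\ and independent of time, with $\E(c_0^\beta)<\infty$ for some $\beta>3$. Then the convergence to the Airy$_2$ process holds for almost every realization of $c$.
\end{cor}
\begin{proof}
Choose $M$ such that the positions with $c_x\leq M$ have positive density. Because of these positions, (G3) still defines the process. Now replace $c_x$ by $0$ for $|x|>Kt$. This affects $h_t$ on $[-t,t]$ only if clocks ring successively, before time $t$, at all positions between $Kt$ and $t$, or between $-Kt$ and $-t$. If $K$ is a large constant, then for large $t$ each of these stretches contains at least $2(1+2M)t$ positions of total rate at most $1+2M$. The probability of this event therefore tends to zero. By the Borel-Cantelli lemma, $\max_{|x|\leq Kt}c_x=o(t^{1/\beta})$ almost surely, so Corollary~\ref{CorAiry} applies to the modified field.
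\end{proof}

\section{General initial conditions}\label{SectGeneral}
Set $\|f\|=\sup_X|f(X)|/(1+|X|)$. We say that $f_n\to f$ \emph{boundedly} if the convergence is locally uniform and $\sup_n\|f_n\|<\infty$. For continuous $f$ with $\|f\|<\infty$, the KPZ fixed point is the Markov process
\begin{equation}
\fh(T,X;f)=\sup_{Y\in\R}\bigl\{f(Y)+{\cal L}(Y,0;X,T)\bigr\},
\end{equation}
where ${\cal L}$ is the directed landscape~\cite{MQR21,DOV22,NQR20}. We use two known facts.
\begin{itemize}
\item[(F1)] Let the rate field be a fixed constant. If $\fh^\e(0,\cdot)\to f$ boundedly, then the finite-dimensional distributions of $\fh^\e(T,\cdot)$ converge to those of $\fh(T,\cdot\,;f)$. See~\cite{MQR21} for TASEP and~\cite{QS23,ACH24} for ASEP.
\item[(F2)] If $f_n\to f$ boundedly, then almost surely $\fh(T,\cdot\,;f_n)\to\fh(T,\cdot\,;f)$ locally uniformly. This holds because ${\cal L}(Y,0;X,T)+(X-Y)^2/T$ is continuous and grows at most like a power of $\ln(2+|X|+|Y|)$~\cite{DOV22}.
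\end{itemize}
We first treat the random initial conditions $\nu$. Then we reach deterministic ones by conditioning and (G1), a step which is also used in~\cite{QS23}.

\subsection{Two-sided random initial conditions}
Fix $T>0$, $\lambda>K$ and $\sigma\in\{1,-1\}$. Take $\nu$ with $\rho_\pm=\frac12\mp\frac14\sigma\lambda\e^{1/2}$ and with $k$ such that $-\e^{1/2}k\to\fg(0)-\sigma$. Denote by $W^\e$ and $V^\e$ the profiles (\ref{eqScaling}) at times $0$ and $T$ for this initial law.

Let ${\cal C}_\sigma$ be the set of continuous $f$ with $f(X)/|X|\to-\sigma\lambda$ as $|X|\to\infty$. With the distance $\|f-f'\|$ it is a Polish space. We have $\ln\omega\sim2\sigma\lambda\e^{1/2}$, and $W^\e(X)-W^\e(0)+\sigma\lambda|X|$ is a centered random walk. By Donsker's theorem, together with Kolmogorov's maximal inequality on dyadic blocks, $W^\e$ converges in law in ${\cal C}_\sigma$ to
\begin{equation}
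W(X)=\fg(0)-\sigma+\sigma{\sf E}+\sqrt2B(X)-\sigma\lambda|X|.
\end{equation}
Here ${\sf E}$ is exponential of rate $\lambda$ and $B$ is a two-sided standard Brownian motion. They are independent of each other and of ${\cal L}$. By the support theorem for Gaussian measures, every $f\in{\cal C}_\sigma$ with $|f(0)-\fg(0)|<1$ belongs to the support of $W$.

\begin{lem}\label{LemReference}
For any rate fields bounded by $\bar c$, the pair $(W^\e,V^\e)$ converges in law to $(W,\fh(T,\cdot\,;W))$ in ${\cal C}_\sigma\times C(\R)$. Moreover, $\|V^\e\|$ is tight.
\end{lem}
\begin{proof}
Let $G=\prod_ig_i(\sigma W^\e(X_i))$ and $F=\prod_jf_j(-V^\e(X_j'))$ be finite products, with $g_i,f_j:\R\to[0,1]$ continuous and increasing. Because of the sign in (\ref{eqScaling}), they are monotone in the directions required by Corollary~\ref{CorZ}. So $\E(GF)$ lies between its values for the constant fields $0$ and $\bar c$. By (F1) and the Skorokhod representation of $W^\e\to W$, both values converge to the corresponding expectation for $(W,\fh(T,\cdot\,;W))$. By Lemma~\ref{LemTest}(a), the finite-dimensional distributions of the pair converge.

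It remains to prove tightness. By (G2) we can couple the occupation variables so that they stay between those of two stationary processes, of densities $\frac12\pm\frac14\lambda\e^{1/2}$. Every increment of $V^\e$ then lies between the increments of two rescaled random walks with drifts $\pm\lambda$. Since $V^\e(0)$ is tight, $V^\e$ is tight in $C(\R)$ and $\|V^\e\|$ is tight in $\R$.
\end{proof}

\subsection{Deterministic initial conditions (Result~\ref{ResFP})}
\begin{proof}[Proof of Result~\ref{ResFP}]
We start with a single time $T$. Let $F$ be a bounded, continuous and increasing functional on $C([-R,R])$. Take $\sigma=1$ and a function $f\in{\cal C}_1$ with $f<\fg$ everywhere and $f(0)>\fg(0)-1$. Let $O_r$ be the ball of radius $r$ around $f$ in ${\cal C}_1$.

If $r$ and then $\e$ are small enough, every element of $O_r$ lies below $\fg^\e$. Outside a fixed compact set this follows from $\lambda>K$, and inside it from the uniform convergence of $\fg^\e$. By (G1),
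\begin{equation}
\E F\bigl(\fh^\e(T,\cdot)\bigr)\geq\E\bigl(F(V^\e)\,\big|\,W^\e\in O_r\bigr).
\end{equation}
The ball has positive probability for $W$, and its boundary has probability zero except for countably many $r$. Let $\e\to0$ using Lemma~\ref{LemReference}, and then $r\to0$ using (F2). This gives
\begin{equation}\label{eqLiminf}
\liminf_{\e\to0}\E F\bigl(\fh^\e(T,\cdot)\bigr)\geq\E F\bigl(\fh(T,\cdot\,;f)\bigr).
\end{equation}
For large $n$ we may take $f=\min\{\fg-1/n,\,n-\lambda|X|\}$. These functions converge boundedly to $\fg$, so (\ref{eqLiminf}) holds with $f=\fg$. The same argument with $\sigma=-1$ and $f=\max\{\fg+1/n,\,\lambda|X|-n\}$ gives the matching bound on the $\limsup$. By Lemma~\ref{LemTest}(b), $\fh^\e(T,\cdot)$ converges in law to $\fh(T,\cdot\,;\fg)$ in $C(\R)$.

Next we show that $\|\fh^\e(T,\cdot)\|$ is tight. For $\sigma=1$ the variable $\Xi^\e=\sup_X\{W^\e(X)+K(1+|X|)\}$ is tight, being a continuous function of $W^\e\in{\cal C}_1$. We have $\fg^\e\geq W^\e-\Xi^\e$. Hence $\fh^\e(T,\cdot)\geq V^\e-\Xi^\e$ by (G1), when the same clocks are used. The choice $\sigma=-1$ gives an upper bound of the same kind, and Lemma~\ref{LemReference} yields the claim.

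Now consider times $T_1<T_2<\cdots<T_m$. Along subsequences, the Skorokhod representation lets us assume that $\fh^\e(T_1,\cdot)$ converges boundedly almost surely. The rates after time $T_1$ form again a rate field bounded by $\bar c$, so the single-time statement applies conditionally on the past. The Markov property and induction on $m$ finish the proof.
\end{proof}

\section{Stationary initial condition}\label{SectStat}
\subsection{The exclusion process}
\begin{prop}\label{PropConvex}
For the stationary initial condition and $c\leq c'$, we have $h^c_t(x)\cx h^{c'}_t(x)$.
\end{prop}
\begin{proof}
Work in a box with $N>|x|$ and $\rho_\pm=\rho$, so that $\omega=1$. For $k\in x+2\Z$ take $G=\Id_{h(0)\leq0}$ and $F=\Id_{h(x)>k}$. This pair is admissible with $\theta=1$. Summing over the initial height $-2j$ at the origin,
\begin{equation}
\langle G,P^c_{0,t}F\rangle=\sum_{j\geq0}\Pb\bigl(h^c_t(x)-2j>k\bigr)=\tfrac12\,\E\bigl(h^c_t(x)-k\bigr)_+,
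\end{equation}
where $h^c_t$ starts with $h_0(0)=0$. By Proposition~\ref{PropBox} this is non-decreasing in $c$. The increment $|h_t(x)-h_0(x)|$ is at most twice the number of rings at $x$, so by (G3) the monotonicity survives the limit $N\to\infty$. It extends to all real $k$, since the expectation is affine in $k$ between lattice points.

By stationarity, $\E h^c_t(x)=(1-2\rho)x+2\rho(1-\rho)t$ for every $c$. Equality of the means and the ordering of $\E(\,\cdot-k)_+$ for all $k$ characterize the convex order.
\end{proof}

\begin{cor}\label{CorBR}
Let $\chi=\rho(1-\rho)$ and $x=\lfloor(1-2\rho)t\rfloor$. For every rate field, $\Var h^c_t(x)$ is of exact order $t^{2/3}$ as $t\to\infty$, and
\begin{equation}\label{eqBR}
\frac{\E h^c_t(x)-h^c_t(x)}{2\chi^{2/3}t^{1/3}}\longrightarrow\zeta_{\rm BR}\quad\textrm{in law}.
\end{equation}
\end{cor}
\begin{proof}
For the constant fields $0$ and $\bar c$, the order of the variance is proven in~\cite{BS10} and the limit law in~\cite{FS06,BFP10,Agg18}. The variance for $c$ lies between the two by Proposition~\ref{PropConvex}. Let $Y^c_t$ be the left side of (\ref{eqBR}). For the two constant fields, the variance bound gives $\E(Y_t-s)_+\to\E(\zeta_{\rm BR}-s)_+$ for all $s$. By Proposition~\ref{PropConvex} the same holds for $Y^c_t$. These are convex functions of $s$, so their derivatives converge too, which is (\ref{eqBR}).
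\end{proof}

\subsection{The KPZ equation (Result~\ref{ResStat})}
Let $\rho=1/2$, let $c$ be constant, and set $r=1+2c$. In our units, the theorem of Bertini and Giacomin~\cite{BG97} states that as $r\to\infty$
\begin{equation}\label{eqBG}
r^{-1}\bigl(\tfrac12r^3T-h^c_{r^3T}(\lfloor r^2Y\rfloor)\bigr)\longrightarrow{\cal H}(T,Y)+T/24\quad\textrm{in law}.
\end{equation}
Bal\'azs, Quastel and Sepp\"al\"ainen~\cite{BQS11} proved that there are constants $C,C_0$ such that, for all large $r$,
\begin{equation}\label{eqBQS}
\Var h^c_t(0)\leq Ct^{2/3}\quad\textrm{for }t\geq C_0r^3.
\end{equation}

\begin{proof}[Proof of Result~\ref{ResStat}]
The first statement is Proposition~\ref{PropConvex}. For the others, fix $X$ and set
\begin{equation}
B_n(c)=n^{-1}\bigl(\tfrac12n^3-h^c_{n^3}(\lfloor n^2X\rfloor)\bigr).
\end{equation}
Define $c_n(T)$ by $1+2c_n(T)=nT^{-1/3}$. By (\ref{eqBG}), $B_n(c_n(T))$ converges in law to $A_T(X)$ as $n\to\infty$.

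This sequence is centered and bounded in $L^2$. Indeed, with $t=n^3$ and $t_0=C_0r^3$, write $h_t(0)$ as the increment of the height at the origin over $[0,t+t_0]$ minus its increment over $[t,t+t_0]$. By stationarity and (\ref{eqBQS}), both have variance $\Or(n^2)$. The spatial increment $h_t(x)-h_t(0)$ has variance $|x|$.

For $T\leq T'$ and large $n$ we have $0\leq c_n(T')\leq c_n(T)$. Proposition~\ref{PropConvex} gives
\begin{equation}
B_n(0)\cx B_n(c_n(T'))\cx B_n(c_n(T)).
\end{equation}
The convex order passes to limits of sequences which are bounded in $L^2$. This proves $A_{T'}(X)\cx A_T(X)$. For $X=0$, the first variable converges to $2^{-1/3}\zeta_{\rm BR}$ by (\ref{eqBR}), which gives the last statement.
\end{proof}

\appendix

\section{Increasing test functions}
\begin{lem}\label{LemTest}
(a) Random vectors $Y_n$ in $\R^d$ converge in law to $Y$ if $\E\prod_if_i(Y_{n,i})\to\E\prod_if_i(Y_i)$ for all continuous increasing $f_i:\R\to[0,1]$.

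(b) Random elements $Y_n$ of $C([-R,R])$ converge in law to $Y$ if $\E F(Y_n)\to\E F(Y)$ for all bounded continuous increasing $F$.
\end{lem}
\begin{proof}
In (a), the assumption gives the convergence of the joint survival functions at their continuity points.

For (b), fix $f_1,\ldots,f_k\in C([-R,R])$. The numbers $\max(Y_n-f_i)$ and $\min(Y_n-f_i)$ are continuous increasing functions of $Y_n$, so they converge jointly in law by (a). Hence so do the uniform distances from $Y_n$ to $f_1,\ldots,f_k$. Therefore $\liminf\Pb(Y_n\in O)\geq\Pb(Y\in O)$ for every finite union $O$ of open balls. By separability this extends to all open sets.
\end{proof}

\section{A sum of $q$-products}
\begin{lem}\label{LemSum}
With the notation of (\ref{eqa}) and (\ref{eqPsi}),
\begin{equation}
\sum_{j\in\Z}w(j)=a(\bar c),\qquad0\leq w(j)\leq\frac{q^{|j|}}{1-q},\qquad a(\bar c)\leq(1+\bar c)\ln(2+2\bar c).
\end{equation}
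\end{lem}
\begin{proof}
Let $\psi_n(j)=\prod_{i=0}^n\psi_0(j+i)$. For $n\geq1$ we have $\psi_{n-1}(j)=(1+q^{j+n})\psi_n(j)$ and $\psi_{n-1}(j+1)=(1+q^j)\psi_n(j)$. Hence
\begin{equation}
\psi_{n-1}(j)-\psi_n(j)=\frac{q^n}{1-q^n}\bigl(\psi_{n-1}(j+1)-\psi_{n-1}(j)\bigr).
\end{equation}
The last bracket is non-negative and its sum over $j$ is one. Summing over $j$ and $n$ gives the identity. The bound on $w$ follows from $\psi_0(j)\leq q^{-j}$ for $j\leq0$, and from $1-\psi(j)\leq q^j/(1-q)$ for $j\geq0$. Finally, the inequality between arithmetic and geometric means gives $1-q^n\geq n(1-q)q^{n/2}$, so that
\begin{equation}
a(\bar c)\leq\frac1{1-q}\ln\frac1{1-\sqrt q}\leq\frac1{1-q}\ln\frac2{1-q}.\qedhere
\end{equation}
\end{proof}

\end{document}
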